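\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\zbar}{\bar z}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Higher integrability of the Hessian]{Nonlinear Beltrami operators, H\"older estimates and higher integrability of the Hessian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\frenchspacing

\begin{abstract}
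We show that for autonomous nonlinear Beltrami equations a H\"older estimate for the gradient forces higher integrability of the second derivatives. As a consequence, minimisers of uniformly convex integrals in the plane lie in $W^{2,p}$, and solutions of planar fully nonlinear elliptic equations lie in $W^{3,p}$, with $p-2=K^{-1/2+o(1)}$ as the ellipticity constant $K$ tends to infinity. Astala's theorem gives only the order $1/K$. The power $1/2$ is optimal in both cases.
\end{abstract}

\maketitle

\section{Introduction}

\noindent We study the second derivatives of $W^{1,2}_{\loc}$-solutions to the autonomous nonlinear Beltrami equation
\begin{equation}\label{auto}
\partial_{\zbar}f(z)=\cH(\partial_zf(z))\qquad\text{a.e.}
\end{equation}
The structure function $\cH:\C\to\C$ is $k$-Lipschitz, $k=\frac{K-1}{K+1}<1$, and no further smoothness is assumed.

The directional derivatives of a solution are $K$-quasiregular \cite{ACFJK}. Hence the theorems of Morrey \cite{Mor} and Astala \cite{Ast} give
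\begin{equation}\label{classical}
f\in C^{1,1/K}_{\loc},\qquad f\in W^{2,p}_{\loc}\quad\text{for } p<2+\frac{2}{K-1}.
\end{equation}
Astala, Clop, Faraco, J\"a\"askel\"ainen and Koski asked for the optimal H\"older exponent in \cite{ACFJK} and improved $1/K$ in \cite{ACFJK2}. Recently Huang and Zhu \cite{HZ} proved that the answer is $\frac3{2K+1}$. The question whether the Sobolev exponent in \eqref{classical} can be improved was posed in \cite{ACFJK2}, and it is not answered by the H\"older theory, as noted in \cite{HZ}. For a general $\cH$ there is little room: the solution $z^2|z|^{\frac{3}{2K+1}-1}$ from \cite{ACFJK} is not in $W^{2,p}_{\loc}$ for $p=2+\frac3{K-1}$.

We show that for the two classical problems contained in \eqref{auto} the exponent can be improved by a whole power of $K$. The first is Hilbert's nineteenth problem. Let $F\in C^{1,1}(\R^2)$ satisfy $\lambda\le D^2F\le\Lambda$. After multiplying $F$ by a constant,
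\begin{equation}\label{convex}
K^{-1}\le D^2F\le K,\qquad K=\sqrt{\Lambda/\lambda}.
\end{equation}
A local minimiser $u$ of $\int F(\nabla u)$ has locally a stream function $v$, defined by $\nabla v=i\nabla F(\nabla u)$. The map $f=u+iv$ satisfies
\begin{equation}\label{stream}
2\,\partial_{\zbar}f=\nabla u-\nabla F(\nabla u),\qquad 2\,\overline{\partial_zf}=\nabla u+\nabla F(\nabla u).
\end{equation}
This is an equation \eqref{auto} with the same $K$, see \cite{LN} and \cite[Theorem 5]{ACFJK2}.

\begin{thm}\label{minimisers}
There are absolute constants $c,C>0$ with the following property. If $F$ satisfies \eqref{convex}, then every local minimiser of $\int F(\nabla u)$ in a planar domain belongs to $W^{2,p}_{\loc}$ for
\begin{equation}\label{exponent}
p=2+\frac{c}{\sqrt K\,\log (2K)}.
\end{equation}
For every large $K$ there are such an $F$ and a minimiser which does not belong to $W^{2,p}_{\loc}$ for $p=2+C/\sqrt K$.
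\end{thm}

The second problem is the fully nonlinear equation
\begin{equation}\label{fully}
G(D^2u)=0,\qquad \lambda\tr P\le G(M+P)-G(M)\le\Lambda\tr P\quad\text{for }P\ge0.
\end{equation}
In the plane its solutions are of class $C^{2,\alpha}$ by Nirenberg's theorem \cite{Nir}, without any concavity of $G$. Solving for $\Delta u$, we see that $f=\partial_zu$ satisfies \eqref{auto} with a real-valued $\cH$ and with $K=\Lambda/\lambda$.

\begin{thm}\label{nirenberg}
Every $W^{2,2}_{\loc}$-solution of \eqref{fully} in a planar domain belongs to $W^{3,p}_{\loc}$, where $p$ is given by \eqref{exponent} with $K=\Lambda/\lambda$. For every large $K$ there are such a $G$ and a solution which does not belong to $W^{3,p}_{\loc}$ for $p=2+C/\sqrt K$.
\end{thm}

Thus the optimal value of $p-2$ is $(\lambda/\Lambda)^{1/4+o(1)}$ for minimisers and $(\lambda/\Lambda)^{1/2+o(1)}$ for fully nonlinear equations. Neither result can be obtained by differentiating the equation and treating the coefficients as merely measurable. For linear equations with measurable coefficients, in divergence or non-divergence form, Astala's exponent is sharp \cite{AFS}. The explicit H\"older exponents in \cite{BK,Gof,HZ} are of order $1/K$ as well. We have not been able to remove the logarithm from \eqref{exponent}, and we do not determine the optimal exponent for a general $\cH$.

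\medskip

Both theorems rest on a principle which holds for every structure function.

\begin{thm}\label{transfer}
Let $\cH$ be $k$-Lipschitz. Suppose there are $C_0\ge1$ and $\alpha,\kappa\in(0,1]$ such that
\begin{equation}\label{holder}
\osc_{\D(z_0,r)}\partial_zf\le C_0\Bigl(\frac rR\Bigr)^{\alpha}\osc_{\D(z_0,R)}\partial_zf,\qquad 0<r\le R\le\kappa R_0,
\end{equation}
whenever $f$ solves \eqref{auto} in $\D(z_0,R_0)$ and $\partial_zf$ is injective there. Then every solution of \eqref{auto} belongs to $W^{2,p}_{\loc}$ for
\[
p=2+\frac{c\,\alpha}{\log(2C_0K)},
\]
where $c>0$ is an absolute constant.
\end{thm}

By the Sobolev embedding, $W^{2,2+\sigma}\subset C^{1,\sigma/(2+\sigma)}$. Theorem~\ref{transfer} is a converse, up to the logarithm. It is special to autonomous equations, since in the linear theory an improved H\"older exponent need not bring any improved integrability; compare \cite{BK} with \cite{AFS}.

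The proof takes place on the graph of $\cH$, viewed as a surface in $\R^{2\times2}$ on which the determinant is positive, as in \cite{Sve}. At most scales this surface is almost flat, by Dorronsoro's theorem \cite{Dor}. The H\"older estimate is used only at the few remaining scales. When the surface is flat but the equation almost degenerates, we make a linear change of variables, and the area of the surface in the new coordinates drops by a fixed factor. This last idea is modelled on the affine renormalisation in the $W^{2,1+\eps}$-estimate for the Monge--Amp\`ere equation \cite{DFS}. The stopping time argument is a corona construction in the spirit of \cite{DS}, and the treatment of the flat scales is akin to Savin's small perturbation method \cite{Sav}.

Theorem~\ref{transfer} is proved in Section~\ref{transfersec}. In Section~\ref{classicalsec} we verify \eqref{holder} with $\alpha=c/\sqrt K$ for the two classical problems and construct the examples.

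\section{From H\"older estimates to higher integrability}\label{transfersec}

\subsection{Autonomous equation and the hodograph}

We write $g=\partial_zf$ and $\D_r=\D(0,r)$. The oscillation of a map on a set is the diameter of the image. The letters $c,C$ denote positive absolute constants, unless some dependence is indicated. For the standard theory of quasiregular maps we refer to \cite{AIM}. We also need the following facts from \cite[Proposition 2.1, Theorem 1.1]{ACFJK} and \cite[Section 3]{ACFJK2}.

\begin{prop}\label{known}
Let $f$ solve \eqref{auto}.
\begin{enumerate}
\item We have $f\in C^1\cap W^{2,2}_{\loc}$, and both $g$ and the directional derivatives of $f$ are $K$-quasiregular. In particular $|D^2f|^2\le CK\,J(z,g)$.
\item If $f$ is injective in a neighbourhood of $z_0$, then $J(z_0,f)>0$.
\end{enumerate}
\end{prop}

We may always subtract an affine solution from $f$, as this only translates the graph of $\cH$.

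The form $g\,dz+\cH(g)\,d\zbar=df$ is closed. Hence a local inverse $Z$ of $g$ solves the $\R$-linear hodograph equation
\begin{equation}\label{hodo}
\partial_{\bar\xi}Z-\cH_{\bar\xi}\,\overline{\partial_{\bar\xi}Z}+\cH_\xi\,\overline{\partial_\xi Z}=0.
\end{equation}
Since $|\cH_\xi|+|\cH_{\bar\xi}|\le k$, all $W^{1,2}_{\loc}$-solutions of \eqref{hodo} are $K$-quasiregular. Conversely, the inverse of a quasiconformal solution of \eqref{hodo} is locally the $z$-derivative of a solution to \eqref{auto}. The linearity lets us dispose of the branch points of $g$.

\begin{lem}\label{branch}
Assume \eqref{holder}. For every solution $f$ and every point $z_0$ we have $\osc_{\D(z_0,r)}g=O(r^\alpha)$ as $r\to0$.
\end{lem}

\begin{proof}
We may assume that $z_0=0$, $g(0)=0$ and $g=h^m$ near the origin, with $h$ quasiconformal and $m\ge2$. Equation \eqref{hodo} has a quasiconformal solution $Z_1:\C\to\C$ with $Z_1(0)=0$, see \cite[Chapter 6]{AIM}. Applying \eqref{holder} to the corresponding solution of \eqref{auto} gives $|\xi|=O(|Z_1(\xi)|^\alpha)$ as $\xi\to0$.

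For real $t$ the map $\Theta(z)=z-tZ_1(g(z))$ is quasiregular, because away from the origin it has locally the form $(Z-tZ_1)\circ g$. Fix a small $R$, and then $t>0$ such that $t|Z_1\circ g|<R$ on $\partial\D_R$. Then $\Theta$ has exactly one zero in $\D_R$, counting multiplicity. If we had $t|Z_1\circ g|>r$ on all of $\partial\D_r$ for some $r<R$, then $\Theta$ would have $m$ zeros in $\D_r$. So each circle $\partial\D_r$ contains a point where $|g|=O(r^\alpha)$. The claim follows from the quasisymmetry of $h$.
\end{proof}

\subsection{Linear changes of variables}

Write a matrix $B\in\R^{2\times2}$ as $Bz=B_+z+B_-\zbar$, so that $\det B=|B_+|^2-|B_-|^2$. Equation \eqref{auto} says that $Df$ takes its values in the surface
\[
\Gamma=\{B: B_-=\cH(B_+)\}.
\]
A two-dimensional subspace $\Pi\subset\R^{2\times2}$ is called \emph{admissible} if $|B_-|\le k|B_+|$ on $\Pi$. Equivalently, $|B|^2\le K\det B$ on $\Pi$. The conformal matrices form an admissible plane, and so does every tangent plane of $\Gamma$.

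For each admissible $\Pi$ we fix $L_1,L_2\in SL_2(\R)$ with $|L_1|,|L_2|\le K$ such that $L_1\Pi L_2$ is the plane of conformal matrices. To find them, take a basis $B_1,B_2$ of $\Pi$ which is orthonormal for the quadratic form $\det$. Then $B_1^{-1}B_2$ has determinant one, trace zero and norm at most $K$. It is therefore conjugate to multiplication by $\pm i$ through some $L_2$ with $|L_2|^2\le K$, and we put $L_1=L_2^{-1}B_1^{-1}$.

The \emph{coordinates of $\Pi$} are $\xi=(L_1BL_2)_+$ and $\eta=(L_1BL_2)_-$. In these coordinates $\det B=|\xi|^2-|\eta|^2$ and $\Pi=\{\eta=0\}$. For $B,B'\in\Gamma$,
\begin{equation}\label{bilip}
K^{-1}|B-B'|^2\le\det(B-B')\le|\xi-\xi'|^2\le K^4|B-B'|^2 .
\end{equation}
Thus $\xi$ maps $\Gamma$ homeomorphically onto $\C$, and $\Gamma$ is the graph $\eta=\cH^\Pi(\xi)$ of a function with Lipschitz constant less than one. The map $f^\Pi=L_1\circ f\circ L_2$ solves \eqref{auto} with the structure function $\cH^\Pi$. We write $g^\Pi=\partial_zf^\Pi$.

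A \emph{cell} consists of an admissible plane $\Pi$ and a square $Q$ in its $\xi$-plane. We identify $Q$ with the corresponding subset of $\Gamma$, while $|Q|$ always means the area of the square. If $Q$ has side $\rho$, let $\hat Q$ be the concentric disk of radius $4\rho$. Let $a_Q$ be the best affine approximation of $\cH^\Pi$ in $L^2(\hat Q)$. Its linear part $A_Q$ is a weighted average of $D\cH^\Pi$, so $|A_Q|\le1$.

Given $0<\delta\le\eps<\frac12$, we call $Q$ \emph{flat} if $|\cH^\Pi-a_Q|\le\delta\rho$ in $\hat Q$. A flat cell is \emph{elliptic} if $|A_Q|\le1-\eps$, and \emph{degenerate} otherwise.

\begin{lem}\label{cover}
A degenerate cell $Q$ of side $\rho$ can be covered by cells of side $\sqrt\eps\rho$ whose total area is at most $C_1\sqrt\eps\,|Q|$. Here $C_1$ is an absolute constant.
\end{lem}

\begin{proof}
We first note that the $\R$-linear maps $A$ for which the plane $\{\eta=A\xi\}$ is admissible form a closed convex set. Indeed, the quadratic form $k^2|B_+|^2-|B_-|^2$ is at most $\det B$, so it is negative on $\{\xi=0\}$. Its value at $(\xi,A\xi)$ is therefore concave in $A$. This convex set contains $0$, and it contains $D\cH^\Pi$ at almost every point. Hence, with $A=A_Q$ and $t=1-\eps$, the plane $\Pi'=\{\eta=tA\xi\}$ is admissible.

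The first coordinate of $\Pi'$ is the $\det$-orthogonal projection onto $\Pi'$. Up to an isometry of $\C$ it equals
\[
\xi'=(I-t^2A^TA)^{-1/2}(\xi-tA^T\eta).
\]
On $Q$ we have $\eta=a_Q(\xi)$ up to an error $\delta\rho$. So $\xi'$ is an affine function of $\xi$ up to an error $\delta\rho/\sqrt\eps\le\sqrt\eps\rho$. The linear part of this function has the singular values $(1-ts^2)(1-t^2s^2)^{-1/2}$, where $s$ runs through the singular values of $A$. Both are at most $2$. The one with $s=|A|>1-\eps$ is at most $3\eps/\sqrt\eps$. Thus in the $\xi'$-plane $Q$ lies in a rectangle with sides $C\sqrt\eps\rho$ and $C\rho$, which we cover by squares.
\end{proof}

We now fix $\eps$ so that $C_1\sqrt\eps\le\frac14$, and put $K_0=2/\eps$. Both are absolute constants.

\subsection{Regularity on flat cells}\label{flatsec}

From here until the last step in the proof of Theorem~\ref{transfer}, we assume \eqref{holder} and put
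\[
T=\alpha^{-1}\log(2C_0K).
\]
We consider a solution $f$ in $\D_1$ such that $g$ is injective and $\osc_{\D_{3/4}}g=1$. Let $E=Df(\overline{\D_{1/2}})\subset\Gamma$.

By \eqref{bilip} and the quasisymmetry of $g$, there is $\rho_0=\rho_0(K,\kappa)>0$ with the following property. If a cell $Q$ meets $E$ and has side at most $\rho_0$, then $\hat Q$ corresponds under $Df$ to a subset of $\D_{3/4}$ of diameter at most $\kappa/4$. Only such cells and their subsquares will be used.

Let $Q$ be a cell of side $\rho$ with plane $\Pi$, and let $Z$ be the inverse of $g^\Pi$. For $B\in Q$ with coordinate $\xi$, set
\[
r_Q(B)=\min_{|\xi'-\xi|=\rho}|Z(\xi')-Z(\xi)|,\qquad\psi_Q(B)=\log\frac{\rho}{r_Q(B)}.
\]
Thus $r_Q(B)$ is the radius of the largest disk about $Z(\xi)$ on which $|g^\Pi-\xi|\le\rho$. The quantity $\psi_Q$ is a substitute for $\log|D^2f|$ at the scale of $Q$.

\begin{lem}\label{crude}
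Let $Q,Q'$ be cells with sides $\rho\ge\rho'$ and possibly different planes. Then
\[
\psi_{Q'}-\psi_Q\le CT\bigl(1+\log(\rho/\rho')\bigr)\qquad\text{on }Q\cap Q'.
\]
\end{lem}

\begin{proof}
Let $B=Df(z)$ and $R=r_Q(B)/K$. By \eqref{bilip}, the oscillation of $g$ on $\D(z,R)$ is at most $CK^C\rho$. By \eqref{holder} and \eqref{bilip} again,
\[
r_{Q'}(B)\ge\frac RK\Bigl(\frac{\rho'}{CC_0K^C\rho}\Bigr)^{1/\alpha}.
\]
It remains to take logarithms.
\end{proof}

On most scales this bound is far too generous. Given a small $\theta>0$, we call $Q$ \emph{regular} if there is a linear map $Y\ne0$ with $|Y|^2\le K_0\det Y$ such that
\begin{equation}\label{regular}
|Z(\xi)-Z(\xi')-Y(\xi-\xi')|\le\theta\rho|Y|,\qquad\xi,\xi'\in\hat Q.
\end{equation}
We always take $\theta\le1/(100K_0)$. Put $w_Q=|Z(Q)|/|Q|$. By a degree argument and the divergence theorem, on a regular cell the three quantities
\begin{equation}\label{comparable}
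\sqrt{w_Q},\qquad\Bigl|\fint_QDZ\Bigr|,\qquad e^{-\psi_Q(B)}\quad(B\in Q)
\end{equation}
are all comparable to $|Y|$, with absolute constants.

Given an integer $N\geq 2$, we divide each square into $N^2$ congruent \emph{children}.

\begin{lem}\label{flat}
There are absolute constants $\theta$, $N$ and $\delta$ with the following property. Let $Q$ be an elliptic cell and $Q'$ a child of $Q$. If $Q$ is regular, or if $\psi_{Q'}(B)>\psi_Q(B)$ for some $B\in Q'$, then $Q'$ is regular.
\end{lem}

\begin{proof}
We choose $\theta$ and $N$ below. Suppose that the claim fails along a sequence $\delta_j\to0$, for possibly varying equations, planes and solutions. We work in the coordinates of the plane in question and denote the maps $f^\Pi,g^\Pi,\cH^\Pi$ by $f_j,g_j,\cH_j$. If $Q$ is regular, let $B$ be any point of $Q'$.

Translate and rescale so that $\rho=r_Q(B)=1$, the point $B$ is the zero matrix and corresponds to $z=0$, and $f_j(0)=0$. Then $|g_j|\le1$ in $\overline{\D_1}$, with equality at some boundary point.

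Along a subsequence, $\cH_j$ converges uniformly in $\overline{\D_1}$ to a linear map $A$ with $|A|\le1-\eps$, and $f_j$ converges uniformly to a Lipschitz solution $f$ of $\partial_{\zbar}f=A\,\partial_zf$. This system has constant coefficients. So $g=\partial_zf$ is smooth and $K_0$-quasiregular, and $|Dg|+|D^2g|\le C$ in $\D_{1/2}$.

\medskip
\noindent{\em Step 1. The maps $g_j$ converge to $g$ locally uniformly.}\quad
Otherwise there are points $z_j\to z_0\in\D_1$ with $g_j(z_j)\to\xi_0\ne g(z_0)$. The maps $h_j(z)=f_j(z)-Df_j(z_j)z$ solve autonomous equations, are quasiregular, and satisfy $Dh_j(z_j)=0$. They converge uniformly to
\[
h(z)=f(z)-\xi_0z-(A\xi_0)\zbar ,
\]
and $J(z_0,h)>0$ because $|A|<1$. Hence $h$ is a diffeomorphism on a small closed disk about $z_0$. For large $j$ the degree of $h_j$ on this disk with respect to $h_j(z_j)$ is therefore one. So $h_j$ is injective near $z_j$, which contradicts Proposition~\ref{known}\,(2).

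\medskip
\noindent{\em Step 2. We have $|Dg(0)|\ge\frac12$.}\quad
By Step 1, $g(0)=0$ and
\begin{equation}\label{taylor}
|g(z)-Dg(0)z|\le C|z|^2,\qquad|z|\le\tfrac12.
\end{equation}
If $\psi_{Q'}(B)>\psi_Q(B)$, then $r_{Q'}(B)<1/N$. Thus $|g_j|\ge1/N$ somewhere in $\D_{1/N}$, and $|Dg(0)|\ge1-C/N$.

If $Q$ is regular, then \eqref{regular} gives $|g_j(z)-Y_j^{-1}z|\le\theta K_0$ in $\overline{\D_1}$. In particular $|Y_j^{-1}|\ge1-\theta K_0$. Comparing with \eqref{taylor} on the circle $|z|=\sqrt\theta$, we get $|Dg(0)|\ge1-C\sqrt\theta$. The claim of this step holds once $\theta$ is small and $N$ is large.

\medskip
\noindent{\em Step 3. Conclusion.}\quad
By Step 2, $|Dg(0)z|\ge|z|/(2K_0)$. For large $j$ we have $|g_j(z)-Dg(0)z|\le CN^{-2}$ in the disk $|z|\le20K_0/N$. If $N$ is large, the image of this disk under $g_j$ contains $\hat Q'$. So, with $Y=Dg(0)^{-1}$, the inverse of $g_j$ differs from $Y$ by at most $CN^{-2}|Y|$ in $\hat Q'$. If $N$ is large compared with $1/\theta$, then $Q'$ is regular. This is a contradiction.
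\end{proof}

From now on $\theta$, $N$ and $\delta$ are fixed.

\subsection{The stopping time argument}

Fix a cell $Q_0$ and subdivide it repeatedly, keeping the plane $\Pi$. Let $\cT$ consist of $Q_0$ and of those descendants which are not strictly contained in a degenerate square of the subdivision. In other words, we stop at the first degenerate square.

\begin{lem}\label{generation}
There is a family $\cM\subset\cT$ such that the counting functions
\[
n(Q)=\#\{P\in\cM:P\supset Q\},\qquad n(B)=\#\{P\in\cM:P\ni B\}
\]
satisfy
\begin{equation}\label{gain}
\psi_Q-\psi_{Q_0}\le CT\,n(Q)\quad\text{on each }Q\in\cT,\qquad\fint_{Q_0}e^{c\,n}\le2.
\end{equation}
The average is taken with respect to area in the $\xi$-plane.
\end{lem}

\begin{proof}
We let $\cM$ consist of three types of squares in $\cT$. The constant $\gamma\in(0,1)$ is chosen below.
\begin{itemize}
\item[(a)] The squares which are not flat.
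\item[(b)] The regular squares which do not have a parent that is both regular and elliptic. This includes $Q_0$ if it is regular.
\item[(c)] The remaining regular squares $Q$ for which $w_Q\le\gamma\,w_{R(Q)}$. Here $R(Q)$ is the smallest square of type (b) or (c) strictly containing $Q$.
\end{itemize}
Type (c) is defined inductively from the top. If $Q$ is regular and not of type (b), then all its strict ancestors up to and including $R(Q)$ are regular and elliptic.

\medskip
\noindent{\em Step 1. The bound for $\psi_Q$.}\quad
Follow the chain of squares from $Q_0$ to $Q$. There are at most $2n(Q)$ steps in which the parent is of type (a) or the child is of type (b) or (c). By Lemma~\ref{crude}, each of them increases $\psi$ by at most $CT$.

In every other step the parent is elliptic. If the child is not regular, then $\psi$ does not increase, by Lemma~\ref{flat}. The steps that remain form runs of regular squares. Each run starts at a square $R$ of type (b) or (c) and ends at a square $P$ with $w_P>\gamma w_R$. By \eqref{comparable}, $\psi$ increases along the run by at most $C+\frac12\log(1/\gamma)$. There are at most $n(Q)$ runs.

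\medskip
\noindent{\em Step 2. The packing condition.}\quad
By the John--Nirenberg lemma for Carleson families, the exponential bound in \eqref{gain} follows once we show that
\begin{equation}\label{carleson}
\sum_{P\in\cM,\ P\subset Q}|P|\le C|Q|\qquad\text{for all }Q\in\cT.
\end{equation}

For type (a) we use Dorronsoro's theorem \cite{Dor}, see also \cite{DS}. For the $1$-Lipschitz function $\cH^\Pi$ it states that
\[
\sum_{P\subset Q}\beta(P)^2|P|\le C|Q|,\qquad\text{where }\beta(P)^2=\frac1{|P|}\fint_{\hat P}|\cH^\Pi-a_P|^2 .
\]
Since $\cH^\Pi-a_P$ is $2$-Lipschitz, a square which is not flat has $\beta(P)\ge c\delta^2$. This proves \eqref{carleson} for type (a).

By Lemma~\ref{flat}, regularity passes from an elliptic square to its children. Hence, on any chain, a square of type (b) is followed by another one only after a square of type (a) has occurred. This proves \eqref{carleson} for type (b).

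For type (c), let $R$ be of type (b) or (c). Let $W$ be the union of finitely many squares $P$ of type (c) with $R(P)=R$; these are disjoint. By Lemma~\ref{flat} we can complete them to a finite partition $\{P_i\}$ of $R$ into regular squares. We have
\[
\int_RDZ=\sum_i\int_{P_i}DZ,\qquad |R|\,w_R=\sum_i|P_i|\,w_{P_i}.
\]
So \eqref{comparable} and the Cauchy--Schwarz inequality give
\[
|R|\sqrt{w_R}\le C_2\sum_i|P_i|\sqrt{w_{P_i}}\le C_2\sqrt\gamma\,|R|\sqrt{w_R}+C_2\bigl(|R\setminus W|\,|R|\,w_R\bigr)^{1/2}.
\]
Choose $\gamma=1/(4C_2^2)$. Then $|W|\le(1-\gamma)|R|$.

Now restrict to finitely many generations, and let $\Sigma_b$ and $\Sigma_c$ be the parts of the sum \eqref{carleson} coming from types (b) and (c). The squares $P\subset Q$ of type (c) with $R(P)\not\subset Q$ are disjoint. Therefore $\Sigma_c\le|Q|+(1-\gamma)(\Sigma_b+\Sigma_c)$, and \eqref{carleson} follows.
\end{proof}

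\subsection{Higher integrability}

\begin{proof}[Proof of Theorem~\ref{transfer}]
Put $\sigma=c/T$, where the absolute constant $c\le\log2$ is chosen below. In particular $\sigma\le\alpha$.

\medskip
\noindent{\em Step 1. Injective gradients.}\quad
Let $f$ be as in Section~\ref{flatsec}. Let $\mu$ be the measure on $\Gamma$ given by area in the $B_+$-plane. By \eqref{bilip}, $\mu$ is at most $CK^C$ times the area in the $\xi$-plane of any admissible $\Pi$.

For $\mu$-almost every $B=Df(z)\in E$, the map $Df$ is differentiable at $z$ and $J(z,g)>0$. Put $\Psi(B)=\log|D^2f(z)|$. If cells with a fixed plane $\Pi$ shrink to $B$, then $e^{\psi_Q(B)}$ tends to the norm of $Dg^\Pi$ at the corresponding point. Hence
\begin{equation}\label{limit}
\Psi(B)\le\lim\psi_Q(B)+CT.
\end{equation}

For $M>0$ define
\[
S=\sup_Q\frac1{|Q|}\int_{Q\cap E}\exp\bigl(\sigma\min\{\Psi-\psi_Q,M\}\bigr)\,d\mu ,
\]
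where the supremum is over all cells which meet $E$ and have side at most $\rho_0$. Clearly $S<\infty$.

Let $Q_0$ be such a cell, and let $Q_i$ be the degenerate squares of its family $\cT$. They are disjoint. Outside $\bigcup_iQ_i$, the estimates \eqref{gain} and \eqref{limit} give
\[
\Psi-\psi_{Q_0}\le C_3T(1+n)\qquad\mu\text{-a.e. in }Q_0\cap E .
\]
Cover each $Q_i$ by the cells $Q'$ of Lemma~\ref{cover}, discarding those which do not meet $E$. On $Q_i\cap Q'\cap E$, Lemma~\ref{crude} and \eqref{gain} give
\[
\min\{\Psi-\psi_{Q_0},M\}\le C_3T\bigl(1+n(Q_i)\bigr)+\min\{\Psi-\psi_{Q'},M\}.
\]
By \eqref{gain} and H\"older's inequality we can choose $c$ so small that $\fint_{Q_0}e^{C_3\sigma T(1+n)}\le2$. Then
\begin{align*}
\int_{Q_0\cap E}e^{\sigma\min\{\Psi-\psi_{Q_0},M\}}\,d\mu
&\le CK^C|Q_0|+C_1\sqrt\eps\,S\sum_ie^{C_3\sigma T(1+n(Q_i))}|Q_i|\\
&\le\bigl(CK^C+\tfrac12S\bigr)|Q_0| .
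\end{align*}
Thus $S\le CK^C$, independently of $M$.

Let $M\to\infty$. Cover $E$ by cells of side $\rho_0$ belonging to the plane of conformal matrices. By quasisymmetry, both their number and the functions $\psi_Q$ on them are bounded in terms of $K$ and $\kappa$. Using Proposition~\ref{known}\,(1), we obtain
\[
\int_{\D_{1/2}}|D^2f|^{2+\sigma}\le CK\int_Ee^{\sigma\Psi}\,d\mu\le C(K,\kappa).
\]
After rescaling, with $p=2+\sigma$,
\begin{equation}\label{local}
\int_{\D(z,R/2)}|D^2f|^p\le C(K,\kappa)\,R^{2-p}\bigl(\osc_{\D(z,R)}g\bigr)^p
\end{equation}
whenever $g$ is injective in $\D(z,R)$.

\medskip
\noindent{\em Step 2. Branch points.}\quad
Let $f$ be any solution with $g$ non-constant. Then $g$ is locally injective outside a discrete set, so only the points $z_0$ of this set remain. Near $z_0$ we have $g-g(z_0)=h^m$ with $h$ quasiconformal. Hence there is $t>0$ such that $g$ is injective in $\D(z,t|z-z_0|)$ for all $z$ close to $z_0$. By \eqref{local} and Lemma~\ref{branch},
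\[
\int_{r<|z-z_0|<2r}|D^2f|^p=O(r^{2-p+\alpha p}).
\]
The exponent is positive because $p-2\le\alpha$. Summing over dyadic $r$ completes the proof.
\end{proof}

\section{H\"older estimates for the classical problems}\label{classicalsec}

\subsection{Minimisers of convex integrals}

The idea is to use the Legendre transform of $f$ as the independent variable. In that variable the symmetry of $D^2F$ yields an energy estimate with constant coefficients.

\begin{prop}\label{varholder}
Let $\cH$ be given by \eqref{stream}, where $F$ satisfies \eqref{convex}. Then \eqref{holder} holds with $C_0=2$, $\alpha=c/\sqrt K$ and some $\kappa=\kappa(K)$.
\end{prop}

\begin{proof}
Let $f=u+iv$ be a solution in $\D_1$ with $g$ injective. We may assume that $f(0)=0$ and $Df(0)=0$. Put
\[
X=\nabla u,\qquad Y=\nabla F(X),\qquad \omega(r)=\osc_{\D_r}g.
\]
Then $X$ and $Y$ are bi-Lipschitz functions of $\bar g=\frac12(X+Y)$. Define
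\[
f^*(z)=Df(z)z-f(z)=a+ib .
\]
The differential of $f^*$ at $z$ is $|z|$ times the differential of $\partial_ef=eg+\bar e\,\cH(g)$, where $e=z/|z|$ is frozen. Hence $f^*$ is $K$-quasiregular and
\begin{equation}\label{jacstar}
J(z,f^*)\ge(1-k)^2|z|^2J(z,g)\ge K^{-2}|z|^2J(z,g).
\end{equation}
In particular $f^*$ is not constant.

\medskip
\noindent{\em Step 1. The map $f^*$ has at most two sheets.}\quad
For $0<t<1$ the map $f_t(z)=f(z)-t^{-1}f(tz)$ is a difference of two solutions, so it is $K$-quasiregular and of class $C^1$. Its derivative $\partial_zf_t=g(z)-g(tz)$ vanishes only at the origin. It has winding number one there, as we see by letting $t\to0$. So the origin is the only branch point of $f_t$. Comparing the turning numbers of a small loop and of its image shows that its local index is two.

As $t\to1$ we have $f_t/(1-t)\to f^*$ locally uniformly. By the Sto\"ilow factorisation and Hurwitz's theorem, $f^*$ has at most one branch point, and its index is two.

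Let $w=a+i\sqrt K\,b$, and let $U_s$ be the component of $\{|w|<s\}$ containing the origin. If $U_s\Subset\D_1$, then $U_s$ is simply connected by the maximum principle. By the Riemann--Hurwitz formula, $w:U_s\to\D_s$ is then a proper map of degree at most two.

We have $U_s\Subset\D_1$ whenever $s\le\kappa\,\omega(\frac12)$, for some $\kappa=\kappa(K)\le\frac12$. Indeed, the injective $K$-quasiregular maps $g$ with $g(0)=0$ and $\omega(\frac12)=1$ form a compact family. So do the corresponding maps $f^*$, and all their limits are non-constant. Each of these has a circle $|z|=r<1$ free of zeros, and by compactness $\min_{|z|=r}|f^*|$ can be taken larger than a positive constant depending only on $K$.

\medskip
\noindent{\em Step 2. The energy estimate.}\quad
Locally we regard $X$ and $Y$ as functions of $(a,b)$. We claim that almost everywhere
\begin{equation}\label{energy}
\bigl(|X_a|^2+K^{-1}|X_b|^2\bigr)J(z,f^*)\le4J(z,g),\qquad
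\bigl(K^{-1}|Y_a|^2+|Y_b|^2\bigr)J(z,f^*)\le4J(z,g).
\end{equation}
Let $A=D^2F(X(z))$, and rotate the axes so that $z=(|z|,0)$. Then
\[
da=|z|\,dX_1,\qquad db=-|z|\,dY_2=-|z|\,(A_{12}\,dX_1+A_{22}\,dX_2).
\]
Consequently
\[
X_a=\frac1{|z|}\Bigl(1,-\frac{A_{12}}{A_{22}}\Bigr),\qquad X_b=\frac1{|z|}\Bigl(0,-\frac1{A_{22}}\Bigr),\qquad J(z,f^*)=|z|^2A_{22}|\det DX|.
\]
Since $A$ is symmetric and positive, $A_{12}^2\le A_{11}A_{22}$. The left-hand side of the first inequality in \eqref{energy} is therefore
\[
\Bigl(A_{22}+\frac{A_{12}^2}{A_{22}}+\frac1{KA_{22}}\Bigr)|\det DX|\le(1+\tr A)|\det DX|\le\det(I+A)|\det DX|=4J(z,g).
\]
The second inequality follows in the same way, with $A^{-1}$ in place of $A$ and with the roles of $a$ and $b$ exchanged.

\medskip
\noindent{\em Step 3. Decay of the oscillation.}\quad
Let $R\le\kappa$ and $s_0=R\,\omega(R)/K$. We use the injectivity of $g$ inside $\D_R$, and \eqref{jacstar} with Step 1 outside $\D_R$. This gives
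\[
\int_{U_{s_0}}J(z,g)\le\pi\,\omega(R)^2+K^2R^{-2}\cdot2\pi s_0^2=3\pi\,\omega(R)^2.
\]
By \eqref{energy}, the Dirichlet integral of $X$ over $U_{s_0}$, computed in the coordinate $w$, is at most $C\sqrt K\,\omega(R)^2$.

In this coordinate the curve $\partial U_s$ has length at most $4\pi s$. As $X$ is a homeomorphism, for almost every $s<s_0$ we get
\[
(\osc_{U_s}X)^2\le4\pi s\int_{\partial U_s}|D_wX|^2\,|dw| .
\]
We integrate this with respect to $ds/s$ over $(e^{-\tau}s_0,s_0)$, as in the Courant--Lebesgue lemma. In $\D_R$ we have $|w|\le4\sqrt K|z|\,\omega(R)$. So $U_{e^{-\tau}s_0}$ contains $\D_r$ with $r=\frac18e^{-\tau}K^{-3/2}R$, and
\[
\tau\,(\osc_{\D_r}X)^2\le C\sqrt K\,\omega(R)^2 .
\]
The coordinate $\sqrt K\,a+ib$ gives the same bound for $Y$. Taking $\tau$ to be a large multiple of $\sqrt K$, we conclude that $\omega(e^{-C\sqrt K}R)\le\frac12\omega(R)$. Iteration gives \eqref{holder}.
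\end{proof}

\subsection{Fully nonlinear equations}

Here we use the equation for finite differences as well as for derivatives. Comparing the two is what produces the square root.

\begin{prop}\label{fullyholder}
If $\cH$ is real-valued, then \eqref{holder} holds with $C_0=C\sqrt K$, $\alpha=c/\sqrt K$ and $\kappa=1$.
\end{prop}

\begin{proof}
Since $\partial_{\zbar}f$ is real, $f=\partial_zu$ for a real function $u\in C^2\cap W^{3,2}_{\loc}$. Put $M=D^2u$. The equation implies that for all points $z,z'$ and unit vectors $e$,
\begin{equation}\label{saddle}
\det\bigl(M(z)-M(z')\bigr)\le0,\qquad|\partial_eM|^2\le-K\det\partial_eM\quad\text{a.e.}
\end{equation}
We also use the distributional identity
\begin{equation}\label{divdiv}
-2\det D^2v=(v_y^2)_{xx}-2(v_xv_y)_{xy}+(v_x^2)_{yy},\qquad v\in W^{2,2}_{\loc}.
\end{equation}

Let $\omega(r)^2=\fint_{\D_r}|M-M_r|^2$, where $M_r$ is the average of $M$ over $\D_r$. Suppose that $u$ is defined in $\D_4$. The properties \eqref{saddle} survive the subtraction of a quadratic polynomial and multiplication by a constant. So we normalise $M_4=0$ and $\omega(4)=1$. Testing \eqref{divdiv} for $v=\partial_eu$ with a cut-off function, we get
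\begin{equation}\label{cacc}
-\int_{\D_3}\det\partial_eM\le C,\qquad\int_{\D_3}|D^3u|^2\le CK.
\end{equation}

\medskip
\noindent{\em Step 1. An estimate in one direction.}\quad
Put $w=u_y$ and $n=-\det D^2w\ge0$. Define
\[
\nu(x)=\int_{-5/2}^{5/2}n(x,y)\,dy,\qquad |x|\le1.
\]
Then $\int_{-1}^1\nu\le C$ by \eqref{cacc}.

Fix $0<h\le1/(2K)$, and denote by $\langle\,\cdot\,\rangle$ the average over the vertical segment from $(x,y-h)$ to $(x,y+h)$. The Hessian of $\langle w\rangle$ is a difference quotient of $M$, so $\det D^2\langle w\rangle\le0$ by \eqref{saddle}. Let
\[
V_{ij}=\langle\partial_iw\,\partial_jw\rangle-\langle\partial_iw\rangle\langle\partial_jw\rangle .
\]
We average \eqref{divdiv} for $v=w$, and subtract \eqref{divdiv} for $v=\langle w\rangle$. This gives
\begin{equation}\label{variance}
(V_{22})_{xx}-2(V_{12})_{xy}+(V_{11})_{yy}\le2\langle n\rangle .
\end{equation}
By Poincar\'e's inequality on the segments and \eqref{saddle},
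\begin{equation}\label{poincare}
|V_{ij}|\le Ch^2\langle|D^3u|^2\rangle,\qquad0\le V_{22}\le CKh^2\langle n\rangle .
\end{equation}

Let $\zeta\ge0$ be a smooth function supported in $[-2,2]$, with $\zeta\le1$ and $\zeta=1$ on $[-1,1]$. Put $V(x)=\int\zeta(y)V_{22}(x,y)\,dy$ and $R=\sqrt K\,h$. Choose $\varphi\in C^{1,1}(\R)$ supported in $[0,2R]$ such that $0\le\varphi(x)\le|x|$, $|\varphi'|\le C$, and
\[
\varphi''=h^{-1}\chi_{[0,h]}\ \text{ on }[0,R],\qquad|\varphi''|\le C/R\ \text{ on }[R,2R].
\]
Test \eqref{variance} with $\varphi(x)\zeta(y)$. By \eqref{poincare} and \eqref{cacc}, the terms containing $V_{12}$ and $V_{11}$ are at most $CKh^2$ in absolute value. Also $V\le CKh^2\nu=CR^2\nu$. Hence
\[
\frac1h\int_0^hV\le CR\int_R^{2R}\nu+2\int_0^{2R}x\,\nu\,dx+CKh^2\le C\int_0^{2R}x\,\nu\,dx+CKh^2 .
\]
The same argument applies for $x<0$. We divide by $h$ and sum over the dyadic values $h\le1/(2K)$. For a fixed $x$, the sum of $|x|/h$ over those $h$ with $|x|\le2\sqrt K\,h$ is at most $4\sqrt K$. Therefore
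\begin{equation}\label{sum}
\sum_h\frac1{h^2}\int_{-h}^hV\le C\sqrt K .
\end{equation}

\medskip
\noindent{\em Step 2. From directions to the mean oscillation.}\quad
Let $m(x)$ be the average of $u_{yy}(x,\cdot)$ over $[-h/2,h/2]$. The function $V_{22}$ is the variance of $u_{yy}$ on a vertical segment, and for $|y|\le h/2$ this segment contains $\{x\}\times[-h/2,h/2]$. Thus
\[
\int_{-h}^hV\ge\frac12\int_{\D_{h/2}}|u_{yy}-m(x)|^2\ge\frac12\|u_{yyy}\|^2_{H^{-1}(\D_{h/2})},
\]
where the norm is dual to the Dirichlet norm on $W^{1,2}_0(\D_{h/2})$.

Any direction $e$ can play the role of the $y$-axis. Every third derivative of $u$ is a linear combination of the derivatives $\partial_e^3u$ in four fixed, pairwise non-parallel directions. By the inequality of Ne\v cas \cite{Nec},
\[
\|M-M_r\|_{L^2(\D_r)}\le C\|DM\|_{H^{-1}(\D_r)}.
\]
So \eqref{sum} yields $\sum_h\omega(h/2)^2\le C\sqrt K$. Consequently one of the first $C\sqrt K$ terms of this sum is at most $\frac14$.

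\medskip
\noindent{\em Step 3. Iteration.}\quad
After rescaling, we have shown that for each radius $R$ there is $R'\in[e^{-C\sqrt K}R,R/2]$ with $\omega(R')\le\frac12\omega(R)$. Since $g$ is open or constant, its oscillation on a disk equals its oscillation on the boundary. Hence \eqref{cacc} gives $\osc_{\D_{R/2}}g\le C\sqrt K\,\omega(R)$. Trivially $\omega(R)\le C\osc_{\D_R}g$. Iterating the first estimate and applying the other two at the ends, we obtain \eqref{holder}.
\end{proof}

\subsection{Sharpness of the power}

\begin{proof}[Proof of Theorems~\ref{minimisers} and~\ref{nirenberg}]
The positive statements follow from Theorem~\ref{transfer} together with Propositions~\ref{varholder} and~\ref{fullyholder}.

The examples are glued from solutions of constant coefficient equations in sectors, in the manner of \cite{PS}. Given $\mu>1$ and an angle $\vartheta_0$, put
\[
\zeta=x+i\mu y,\qquad\phi=\arctan(\mu\tan\vartheta_0),\qquad\phi^*=\arctan(\mu\cot\vartheta_0).
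\]
On the ray $\vartheta=\vartheta_0$ we have $\arg\zeta=\phi$ and $\arg\partial_\vartheta\zeta=\pi-\phi^*$. Let $\varpi=e^{2i\vartheta_0}$.

\medskip
\noindent{\em The fully nonlinear equation.}\quad
Take $\mu=\sqrt K$ and $\vartheta_0=\pi/6$, and define $\alpha$ by $(1+\alpha)\phi=\phi^*$. Then $\alpha\sqrt K\to4/(\pi\sqrt3)$ as $K\to\infty$. Let
\[
u=\Im\zeta^{2+\alpha}\quad\text{for }|\vartheta|\le\vartheta_0,\qquad u(\varpi z)=-u(z).
\]
This extension is the even reflection across the ray $\vartheta=\vartheta_0$. By the choice of $\alpha$ we have $\partial_\vartheta u=0$ on that ray, so $u\in C^2(\C)$. In the central sector $Ku_{xx}+u_{yy}=0$. We put $f=\partial_zu$.

\medskip
\noindent{\em The variational problem.}\quad
Take $\vartheta_0=\pi/8$, and define $\alpha$ and $\tau$ by
\[
(1+2\alpha)\phi=\phi^*,\qquad\tau=\cot\bigl((1+\alpha)\phi\bigr)=\cot(\phi^*-\alpha\phi).
\]
As $\mu\to\infty$ we have $\alpha\mu\to2/\pi$ and $\tau\mu\to\sqrt2$. Let
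\[
f=u+iv=\Re\zeta^{1+\alpha}+i\tau\Im\zeta^{1+\alpha}\quad\text{for }|\vartheta|\le\vartheta_0,\qquad f(\varpi z)=if(z).
\]
This extension is the reflection across the ray $\vartheta=\vartheta_0$ which exchanges $u$ and $v$. The two expressions for $\tau$ say that $u=v$ and $\partial_\vartheta u=-\partial_\vartheta v$ on that ray. So $f\in C^1(\C)$.

In the central sector $\nabla v=iA\nabla u$ with $A=\operatorname{diag}(\tau\mu,\tau/\mu)$. In the other sectors the same holds with a rotation conjugate of $A$ or of $A^{-1}$. For large $\mu$ these symmetric matrices have their eigenvalues in $[K^{-1},K]$, where $K=\mu/\tau$. Note that $K/\mu^2\to1/\sqrt2$.

\medskip
\noindent{\em Both maps solve autonomous equations.}\quad
In both cases $0<\alpha<1$ for large $K$, and $g=\partial_zf$ satisfies $g(\varpi z)=\varpi g(z)$. In the central sector $g$ is the image of $\zeta^\alpha$ under an orientation-preserving linear map. So $g$ maps this sector homeomorphically onto a sector of opening less than $\pi$. The opening is congruent to $2\vartheta_0$ modulo $2\pi$, and hence equal to $2\vartheta_0$. It follows that $g$ is a homeomorphism of $\C$.

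The function $\cH=\partial_{\zbar}f\circ g^{-1}$ is continuous, and on each image sector it is linear with norm at most $k$. Thus it is $k$-Lipschitz.

In the first case $\cH$ is real-valued, and $u_{z\zbar}=\cH(u_{zz})$ is an equation \eqref{fully} with $\Lambda/\lambda=K$. In the second case $\nabla u$ is a strongly monotone, piecewise linear function of $\bar g$, so it is a homeomorphism as well. Then $-i\nabla v$ is a continuous, piecewise linear function of $\nabla u$ with symmetric derivative. Hence it equals $\nabla F(\nabla u)$ for some $F$ satisfying \eqref{convex}. The function $u$ solves the Euler--Lagrange equation, and so it is a local minimiser.

Finally, $D^2f$ is homogeneous of degree $\alpha-1$. Therefore $f\notin W^{2,p}_{\loc}$ for $p\ge2/(1-\alpha)$, and $2/(1-\alpha)\le2+C/\sqrt K$ for large $K$.
\end{proof}

\end{document}
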